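# The unitary dual of p-adic symplectic and split odd orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations of Sp(2n,F) and split SO(2n+1,F), for every n and every non-archimedean local field F of characteristic zero. An irreducible representation has a good parity part and finitely many other components, and we expand the latter as Laurent polynomials in Speh representations. The representation is unitary exactly when its good parity part is of Arthur type, these polynomials have only simple poles, and a parity rule holds. We also describe the components with simple poles combinatorially. It follows that the Aubert involution and the Jantzen decomposition preserve unitarity.

## 1. Introduction

### 1.1. Previous results

Mœglin [M1] decomposed the representations unitarily induced from members of Arthur packets. The larger problem behind that work is to find all irreducible unitary representations. Tadić [T1] solved it for GL(n,F). For Sp(2n,F) and split SO(2n+1,F), the answer was known for the following classes:

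- generic representations [LMT] and unramified representations [B, MT];
- representations of corank at most three [T3], and of corank four [LLW];
- representations of good parity [AM];
- representations induced from Arthur type by Speh representations with twists smaller than 1/2 [AM, H2];
- representations of purely bad parity [Lo].

The general problem is recorded as open in [Lo]. Theorems A and B below solve it. Like [AM], we rely on Arthur's classification [Ar].

### 1.2. Components

Put $\nu=|\det|$, and write $\times$ and $\rtimes$ for normalized parabolic induction. In a Grothendieck group, *simple* means the class of an irreducible representation, *effective* means the class of a representation, and *factor* means composition factor.

An irreducible representation is *weakly real* if it is a factor of some $\rho_1\nu^{s_1}\times\dots\times\rho_k\nu^{s_k}\rtimes\sigma$, with $\rho_i$ self-dual cuspidal, $s_i$ real and $\sigma$ cuspidal. Every irreducible representation has the form $\theta\rtimes\pi$ with $\pi$ weakly real. Here $\theta$ is supported on real twists of non-self-dual unitary cuspidals, one chosen from each dual pair. This representation is unitary if and only if $\theta$ and $\pi$ are [T2]. So it suffices to treat weakly real $\pi$.

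A *vertex* is a triple $v=(\rho,a,b)$ with $\rho$ self-dual cuspidal and $a,b\ge1$. Its *level* is $a+b-1$. Let $u_v$ be the unitary Speh representation built on $\rho$ with $b$ Langlands segments of length $a$. Call $v$ *good* if $\rho\otimes S_a\otimes S_b$ has the type of the dual group, and *bad* otherwise. The *neighbours* $(\rho,a\pm1,b)$ and $(\rho,a,b\pm1)$ have the other parity.

For $0\le t\le\frac12$ put
$$
x_v=u_v\nu^{t},\quad x_v'=u_v\nu^{t-1}\quad(v\text{ good}),\qquad
x_v=u_v\nu^{t-1/2},\quad x_v'=u_v\nu^{t+1/2}\quad(v\text{ bad}).
$$
For fixed $(\rho,t)$ these are supported on a single cuspidal line. It is the good parity line for $t=0$ and the bad parity line for $t=\frac12$.

The Jantzen decomposition identifies a weakly real $\pi$ with its good parity part $\pi_0$ together with *components* $\pi_{\rho,t}$, $0<t\le\frac12$, almost all trivial.

- If $t<\frac12$ (the *interior* case), $\pi_{\rho,t}$ is a simple element of the Grothendieck ring $R$ of representations of general linear groups supported on the line.
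- If $t=\frac12$ (the *boundary* case), it is a simple element of the Grothendieck group $\bar R$ of representations of classical groups supported on the line and $\sigma$. The map $\tau\mapsto\tau\rtimes\sigma$ identifies $\bar R$ with the ring $R/(\tau-\tau^\vee)$.

### 1.3. Expansions

Fix $(\rho,t)$, and set $x_{(a,b)}=1$ if $ab=0$. Then
$$
x_vx_v'=P_v:=M_v^++M_v^-,\qquad M_v^+=x_{(a-1,b)}x_{(a+1,b)},\quad M_v^-=x_{(a,b-1)}x_{(a,b+1)}.\tag{1}
$$
We show in §3 that every element of $R$ is uniquely a Laurent polynomial in the $x_v$.

In $\bar R$, relation (1) reads $x_w^2=P_w$ for good $w$. Every element of $\bar R$ is uniquely a combination of *reduced* monomials: Laurent monomials in which each good variable has exponent 0 or 1. In the boundary case, monomials are always understood to be reduced.

We call these expressions *expansions*. A component is **thin** if all exponents in its expansion are at least $-1$. A vertex $v=(\rho,a,b)$ is **active at** $t>0$ if the expansion of $\pi_{\rho,t}$ has a pole at $x_v$. Let $E_v(t)\subset\mathbb Z/2$ be the set of parities of the exponents of $x_v$ in that expansion.

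Suppose $\pi_0$ is of Arthur type. A good $v$ is **active at** $0$ if $u_v\rtimes\pi_0$ is reducible. For bad $v$, put $e_v(\pi')=0$ if $u_v\nu^{1/2}\rtimes\pi'$ is irreducible, and $e_v(\pi')=1$ otherwise. Define
$$
E_v(0)=\Big\{e_v(\pi')\ :\ \pi'\text{ a factor of }\Big(\prod_{w\text{ a neighbour of }v}u_w\Big)\rtimes\pi_0\Big\}.
$$

### 1.4. Results

**Theorem A.** *A weakly real irreducible representation $\pi$ is unitary if and only if:*

**(U1)** *$\pi_0$ is of Arthur type.*

**(U2)** *Every component $\pi_{\rho,t}$ is thin.*

**(U3)** *Whenever $v$ is active at $t\in[0,\frac12]$,*
$$
\sum_{t<s\le 1/2}E_v(s)=\{0\}\ \text{ if $v$ is good},\qquad \sum_{0\le s<t}E_v(s)=\{0\}\ \text{ if $v$ is bad}.
$$

The sums are sums of subsets of $\mathbb Z/2$.

To list the thin components, we define *$v$-pairs* of monomials. Let $m$ be a monomial not involving $x_v$.

- In the interior case, a $v$-pair is a set $\{mM_v^+/x_v,\ mM_v^-/x_v\}$.
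- In the boundary case $v$ must be bad. Modulo $x_v$, the relation $x_w^2=P_w$ for a neighbour $w$ equates $x_w^2$ with a monomial in bad variables. Multiply $m$ by $\iota_v=M_v^+/M_v^-$ and reduce by these rules. A $v$-pair is a set $\{m/x_v,\ \iota_vm/x_v\}$.

A **flip graph** is a finite nonempty set $\Gamma$ of monomials with the following properties.

1. All exponents are at least $-1$.
2. For each $v$, the monomials with exponent $-1$ at $v$ form a disjoint union of $v$-pairs. This partition is necessarily unique, and its pairs are the *edges labelled $v$*.
3. The resulting graph is connected.
4. In the interior case: along any path whose labels have level at most that of $v$, the edges labelled $v$ multiply alternately by $M_v^+/M_v^-$ and by its inverse.

**Theorem B.** *The thin simple elements of $R$, and of $\bar R$, are exactly the sums $\sum_{m\in\Gamma}m$ with $\Gamma$ a flip graph.*

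The Langlands data can be read from $\Gamma$; see the end of §4. Atobe's algorithms [A1, A2] decide (U1) and compute the data at $t=0$. Unitarity is therefore decided by finite combinatorics, without Kazhdan–Lusztig polynomials or signature computations.

**Corollary C.** *For these groups:*

1. *The Aubert involution preserves unitarity.*
2. *A weakly real $\pi$ is unitary if and only if, for every $\rho$, its Jantzen component $X_\rho(\pi)$ on $\rho\nu^{\mathbb R}$ is unitary.*
3. *If $U$ is an irreducible unitary representation of a general linear group and $\pi$ is irreducible unitary, then $U\rtimes\pi$ is multiplicity free.*

Part 2 is Tadić's preservation conjecture. Parts 1 and 2 were deduced in [H1] from the main conjecture of that paper, which we neither use nor prove. Part 3 extends Mœglin's theorem from Arthur packets to the whole unitary dual.

**Example.** Suppose $\rho\nu^\alpha\rtimes\sigma$ reduces for an integer $\alpha\ge2$, and let $0<t<\frac12$. Then
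$$
\rho\nu^{1+t}=\frac{x_{31}}{x_{21}}+\frac{x_{22}}{x_{11}x_{21}}+\frac{x_{22}}{x_{11}x_{12}}+\frac{x_{13}}{x_{12}}.
$$
The flip graph is a path with labels $(2,1),(1,1),(1,2)$. The representation $\rho\nu^{1+t}\rtimes\sigma$ is a complementary series. Let $s_i\in(0,\frac12)\setminus\{t\}$. By Theorem A, $\rho\nu^{s_1}\times\dots\times\rho\nu^{s_k}\times\rho\nu^{1+t}\rtimes\sigma$ is unitary exactly when an even number of the $s_i$ exceed $t$.

**Method and credit.** Unitary induction can clear the denominators of all components. The induced representation then splits into pieces indexed by monomials, and we compare the signs of the Hermitian form on these pieces one edge at a time.

Testing unitarity by inducing with Speh representations goes back to Tadić and is central in [AM, Lo]. The deformation in Lemma 8 follows the generic case [LMT]. Cluster structures on Grothendieck rings are due to Hernandez and Leclerc [HL]. Our edges are modelled on domino flips in the octahedron recurrence [S], and on its version for symmetric matrices [KP].

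## 2. Results used

**(J) Jantzen decomposition** [J]. For fixed $\sigma$, the Grothendieck group of weakly real representations is the tensor product of the groups attached to the lines $(\rho,t)$. Simples correspond to tensor products of simples. The identification respects Langlands data and Aubert duality. Induction by a representation supported on a line or its dual acts on that tensor factor alone. Also $\tau\rtimes\pi$ and $\tau^\vee\rtimes\pi$ have the same class.

**(G) General linear groups.** The ring $R$ is the polynomial ring on the segments, that is, the essentially square-integrable representations. Number the points of the line by consecutive integers. Let $h_{ij}$ be the segment on $\{i,\dots,j-1\}$, with $h_{ii}=1$ and $h_{ij}=0$ for $i>j$.

- Each nonzero minor of $(h_{ij})$ is simple. It is the *ladder* whose Langlands segments are its diagonal entries [LM1]. Twisted Speh representations are the minors with consecutive rows and columns, and (1) is Dodgson's identity.
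- If $u$ is a twisted Speh representation and $\tau$ is irreducible with $\operatorname{supp}\tau\subset\operatorname{supp}u$, then $u\times\tau$ is irreducible [LM2]. We call this *saturation*.
- Products of irreducible unitary representations are irreducible. The irreducible Hermitian representation $u_v\nu^y\times u_v\nu^{-y}$ is unitary for $0<y<\frac12$ and is not unitary for $\frac12<y<1$ [T1].

**(LT)** [LT, Theorem 1.2]. Let $\tau$ be a ladder on a bad parity line. Let $\tau_+$ be obtained by keeping its Zelevinsky segments of positive centre. Then $\tau\rtimes\sigma$ is irreducible if and only if $\tau_+\times(\tau^\vee)_+$ is.

**(M) Arthur packets** [Ar, M1, M2]. Let $\pi_0$ be of Arthur type and good parity. It is unitary. Its induction by a product of bad $u_v$ is irreducible. Its induction by a product of good $u_v$ is a multiplicity-free sum of representations of Arthur type.

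Each of these summands *absorbs* the vertices used, meaning that its induction by any product of those $u_v$, with repetitions allowed, is irreducible.

The construction of packets treats each $\rho$ separately, so $\pi_0$ is of Arthur type if and only if every $X_\rho(\pi_0)$ is (see [H1]). Aubert duality preserves Arthur type [X].

Discrete series have good parity. Hence (M) shows that the standard modules on a bad parity line are the products of segments, taken up to duality. This gives the description of $\bar R$ in §1.2.

**(AM1)** [AM, Theorem 3.1]. If $\pi$ is unitary, then $\pi_0$ is of Arthur type.

**(AM2)** [AM, Theorem 4.1; H2, Theorem 1.3]. Let $\pi_0$ be of Arthur type and good parity, and let $0<y_i<\frac12$. Then $(\prod_i u_{v_i}\nu^{y_i})\rtimes\pi_0$ is unitary if and only if every $v$ with $u_v\rtimes\pi_0$ reducible occurs an even number of times among the $v_i$.

**Hermitian forms.** Weakly real irreducible representations are Hermitian, by the Langlands classification. We use three standard principles; for the first two see [AM, §2].

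- **(I)** Induction preserves unitarity. If an irreducible Hermitian representation induces to an irreducible unitary one, it is itself unitary.
- **(D)** Along a path of irreducible Hermitian representations obtained by varying inducing exponents, unitarity is constant. All factors at the end of a unitary path are unitary.
- **(H)** In a representation with a nondegenerate invariant Hermitian form, an irreducible Hermitian subrepresentation of multiplicity one is an orthogonal direct summand.

Finally, simples are linearly independent. So a simple that is a linear combination of effective elements is a factor of one of them.

## 3. Expansions

### 3.1. The ring $R$

This subsection applies to the general linear ring of any of our lines. The variables of level $n$ have a common support $I_n$ with $n$ points. The $I_n$ are nested and exhaust the line. Let $R_n$ be the subring supported on $I_n$.

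Passing to contragredients if necessary, write $I_{n-1}=\{1,\dots,n-1\}$ and $I_n=\{1,\dots,n\}$. Put
$$
A=R_{n-1},\qquad Y=(h_{i,n+1-j})_{1\le i,j\le n},\qquad c=(h_{i,n+1})_{1\le i\le n},\qquad z=Y^{-1}c .
$$
Then $\det Y=\pm1$, and $R_n=A[c]=A[z]$ is a polynomial ring over $A$. By Cramer's rule, each $z_j$ is simple up to sign.

Write $g_b=x_{(n-b,b)}$, so that $g_0=g_n=1$, and $w_b=x_{(n+1-b,b)}$. Up to sign, $g_b$ is the leading $b\times b$ minor of $Y$. Replacing its last column by the first $b$ entries of $c$ gives $\pm w_b$. Hence
$$
w_b\in g_{b-1}c_b+\sum_{i<b}Ac_i,\qquad w_b\in\pm g_bz_b+\sum_{i>b}Az_i.\tag{2}
$$

**Lemma 1.**

(a) *The $x_v$ are algebraically independent primes of $R$, and $R\subset\mathbb Z[x_v^{\pm1}]$.*

(b) *Monomials without poles are simple. Effective elements have expansions with nonnegative coefficients.*

(c) *$R[x_u^{-1}:u\ne v]=\mathbb Z[x_u^{\pm1}:u\neq v][x_v,x_v']$.*

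(d) *The simples with a pole at $v$ and nowhere else are the $(x_v')^km$, with $k\ge1$ and $m$ a monomial without poles that does not involve $x_v$.*

*Proof.* (a) By (2), after inverting the $g_b$, the $w_b$ are polynomial coordinates of $R_n$ over $A$. The content of the linear form $w_b$ divides both $g_{b-1}$ and $g_b$. Induction on $n$ gives all the claims.

(b) Multiply the variables in order of increasing level and use saturation. For the second claim, clear denominators and use the linear independence of simples.

(c) Orient the horizontal edges of the grid of vertices from good to bad, and the vertical edges from bad to good. The exchange relations of this quiver are (1). Mutating at all vertices of one parity reverses the quiver, because the two new diagonal arrows in each square cancel. Repeating this and using Dodgson's identity produces every twisted Speh representation on the line, each after finitely many relevant mutations. In particular, every segment is a cluster variable.

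By the Laurent phenomenon [FZ], elements of $R$ remain Laurent when $x_v$ is replaced by $x_v'$. So for $k>0$ the coefficient of $x_v^{-k}$ is divisible by $P_v^k$. This proves (c).

(d) A factor of the effective element $(x_v')^km$ is a nonzero subsum of its expansion, and is divisible by $P_v^k$. Comparing Newton polytopes and extreme coefficients shows that it is the whole sum. These simples, together with the monomials without poles, span all elements with no pole outside $v$. So there are no others. ∎

### 3.2. The ring $\bar R$

Let $t=\frac12$, and suppose the vertices of level $n+1$ are bad. Then $I_{n-1}=\{1,\dots,n-1\}$ and $I_{n+1}=\{0,\dots,n\}$ are self-dual. Keep the notation above, but with $A=\bar R_{n-1}$, which is $\mathbb Z$ for $n\le1$.

Now $Y$ is symmetric, and $\bar R_{n+1}$ is the polynomial ring $A[c,\eta]$, where $\eta=h_{0,n+1}$. Up to sign, the variables $f_b=x_{(n+2-b,b)}$ of level $n+1$ are the leading minors of
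$$
\begin{pmatrix}\eta&c^{T}\\ c&Y\end{pmatrix}.
$$
In particular $f_1=\eta$. Relation (1) reads
$$
w_b^2=f_{b+1}g_{b-1}+f_bg_b.\tag{3}
$$
For $S\subset\{1,\dots,n\}$ put $w_S=\prod_{b\in S}w_b$. The *residue* of an expansion at $v$ is the coefficient of $x_v^{-1}$.

**Lemma 2.**

(a) *The bad variables are pairwise non-associate primes. After inverting them, the reduced monomials form a basis.*

(b) *Multiplication by $f_b$ sends simples of $\bar R_{n+1}$ to simples. Multiplication by $w_S$ sends simples of $A$ to simples. Consequently, Lemma 1(b) holds in $\bar R$.*

(c) *An expansion with at most a simple pole at a bad $v$ belongs to $\bar R[x_u^{-1}:u\text{ bad},\,u\neq v]$ if and only if its residue is $\iota_v$-invariant.*

*Proof.* (a) Invert the $g_b$. By (2), $w_1,\dots,w_n,f_1$ are then polynomial coordinates, and (3) solves successively for the other $f_b$. So (3) is a complete set of relations. The products of a monomial in the $f_b$ with some $w_S$ therefore form a basis over the localization of $A$.

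Next, $f_b$ is linear in $\eta$ with coefficient $\pm g_{b-1}$, and for $b\ge2$ the coefficient of $c_{b-1}^2$ in it is $\pm g_{b-2}$. Induction on $n$ gives both claims.

(b) We use induction on $n$. Call a representation *SI* if it has a unique irreducible subrepresentation, and this occurs with multiplicity one. Nonzero subrepresentations of standard modules, written with increasing negative exponents, are SI. Hermitian duality gives the following, for irreducible $T$ and $\gamma$ on the line:

(∗) If $T\rtimes\gamma$ is SI and is isomorphic to $T^\vee\rtimes\gamma$, it is irreducible.

Call a segment in $I_{n+1}$ *initial* if it contains $0$ and differs from $\eta$. An initial segment contains every segment of $I_{n-1}$ with smaller centre, and so commutes with it. Hence:

(∗∗) If $T$ is a product of initial segments and $\gamma\in A$ is simple, then $T\rtimes\gamma$ embeds in a standard module, and so is SI.

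*Multiplication by $w_S$.* Let $w_b^-$ and $w_b^+$ be the two mutually dual Speh representations representing $w_b$. They are supported on $\{0,\dots,n-1\}$ and $\{1,\dots,n\}$. For a suitable initial segment $\Delta_b$ we have
$$
w_b^-\hookrightarrow\Delta_b\times g_{b-1},\qquad f_{b+1}\hookrightarrow\Delta_b\times w_b^+ .
$$
Let $\gamma\in A$ be simple. By saturation, each $w^-_b$ commutes with initial segments, so
$$
w_S^-\rtimes\gamma\hookrightarrow\prod_{b\in S}\Delta_b\rtimes\Big(\prod_{b\in S}g_{b-1}\rtimes\gamma\Big).
$$
The inner representation is irreducible by induction. So the left side is SI by (∗∗).

Embed $\gamma$ in $\rho_1\times\dots\times\rho_k\rtimes\sigma$, with cuspidals $\rho_i\in I_{n-1}$. The standard intertwining operator
$$w_S^-\nu^s\rtimes\gamma\to w_S^+\nu^{-s}\rtimes\gamma$$
is then the restriction of a product of induced rank-one operators. At $s=0$, the domains of these rank-one operators are irreducible:

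- products of $w_b^\pm$ and $\rho_i$, by saturation;
- $w_b^-\times w_{b'}^+$ with $b\ne b'$, by Lemma 1(d);
- $w_b^-\rtimes\sigma$, by (LT), since the two positive parts are twisted Speh representations with nested supports.

So the leading Laurent coefficient at $s=0$ of each operator is an isomorphism. Their product restricts to an injection $w_S^-\rtimes\gamma\to w_S^+\rtimes\gamma$. The two sides have equal length, so (∗) applies.

*Multiplication by $f_b$.* The segment $\eta$ commutes with all segments of $I_{n+1}$, and it induces irreducibly with tempered representations. Thus for simple $\tau\in\bar R_{n+1}$, the representation $\eta\rtimes\tau$ embeds in a standard module. It is irreducible by (∗).

To treat $f_{b+1}$ with $b\ge1$, we may therefore assume that $\eta$ does not occur in the Langlands data of $\tau$. Then $\tau\hookrightarrow T\rtimes\gamma$ as in (∗∗). By saturation and the isomorphism above,
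$$
f_{b+1}\rtimes\tau\hookrightarrow T\times\Delta_b\times w_b^+\rtimes\gamma\cong T\times\Delta_b\times w_b^-\rtimes\gamma\hookrightarrow T\times\Delta_b\times\Delta_b\rtimes(g_{b-1}\rtimes\gamma).
$$
Now apply (∗∗) and (∗).

(c) Drop the subscript $v$ from $M^\pm$, $P$ and $\iota$. Let $\mathcal B$ be the ring of expansions with no pole at $v$. In $\mathcal B/(x_v)$,
$$
(M^+)^2=(M^-)^2=\kappa,\tag{4}
$$
where $\kappa$ is the product of the four bad variables $x_{(a\pm1,b\pm1)}$. Thus $\iota^2=1$, and $\iota$ permutes the monomials without fixed points. Good variables are not zero divisors in $\mathcal B/(x_v)$, since their squares are nonzero polynomials in bad variables.

Suppose $\xi$ lies in the stated localization, and let $r$ be its residue. By Lemma 1(c), there is a product $m$ of good variables such that $m\xi=\sum_{i=0}^k s_i(P/x_v)^i$, with $s_i\in\mathcal B$ and $k\ge1$. By (4), $m\xi(M^+-M^-)^k\in\mathcal B$. Hence $r(1-\iota)^k=0$. As $(1-\iota)^k=2^{k-1}(1-\iota)$, we get $r=\iota r$.

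Conversely, if $r=r_0(1+\iota)$, then $\kappa\xi-r_0M^-x_v'\in\mathcal B$. So $\xi$ lies in the localization. ∎

## 4. Proof of Theorem B

We treat both cases together. Let $\mathcal R$ be $R_n$ or $\bar R_{n+1}$. A *top monomial* is a monomial without poles in the $w_b$, and in the boundary case also the $f_b$.

**Lemma 3.** *An element of $\mathcal R$ with no pole at any $g_b$ is an $A$-linear combination of top monomials. If it is simple, it is a top monomial times a simple of $A$. Every such product is simple.*

*Proof.* Its coefficients with respect to the top monomials lie in $A$ localized at the $g_b$. By hypothesis they also lie in $A$ localized at variables of lower level, which are bad in the boundary case. These are distinct primes, so the coefficients lie in $A$. The products are simple by saturation and Lemma 2(b). Linear independence gives the remaining claim. ∎

Fix $g=g_b$ with $1\le b<n$. Define the *degree* of a monomial to be the sum of its exponents in $w_{b+1},\dots,w_n$. It lies in $\mathbb Z$ in the interior case and in $\mathbb Z/2$ in the boundary case. This grades the ring of expansions.

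The two members of a $g$-pair have degrees differing by one. The two members of a pair at any other vertex of level at most $n-1$ have equal degree. By Lemmas 1(c) and 2(c), applied to the leading polar coefficient, a homogeneous element of $\mathcal R$ has no pole at $g$.

**Lemma 4.** *There are a simple $H\in\mathcal R$ and a variable $\Phi$ such that multiplication by $\Phi$ sends simples of $\mathcal R$ to simples, and*
$$gH=\Phi+K,$$
*with $K$ effective and homogeneous of degree $\deg\Phi-1$.*

*In the interior case there is a second such identity $gH'=\Phi'+K'$, with $K'$ of degree $\deg\Phi'+1$. In the boundary case $H$ is represented by a ladder, and there is a surjection $H^\vee\times g\to\Phi$ of representations of a general linear group.*

*Proof.* In the interior case take $(H,\Phi)=(c_{b+1},w_{b+1})$ and $(H',\Phi')=(\pm z_b,w_b)$. The Langlands multisegment of $\Phi$ is the sum of those of $g$ and $H$, so $\Phi$ is a factor of $gH$. The same holds for $\Phi'$ with Zelevinsky multisegments. The degrees follow from (2).

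In the boundary case take $\Phi=f_{b+1}$. Let $H$ be the ladder with segments $\{0,\dots,n-b\},\{n-b+1\},\dots,\{n\}$.

The Jacquet module of a ladder is the direct sum of the terms obtained by cutting its segments at strictly increasing points [KL]. Take the whole first segment of $\Phi$ and the last point of each other segment. This gives the summand $H\otimes g$. Hence $\Phi\hookrightarrow H\times g$, and dualizing gives the surjection.

Write $Y=\left(\begin{smallmatrix}X&B\\B^T&C\end{smallmatrix}\right)$ with $X$ of size $b$. Put
$$
p=(c_1,\dots,c_b)^T,\quad q=(z_{b+1},\dots,z_n)^T,\quad r=Bq,\quad \langle\alpha,\beta\rangle=\alpha^TX^{-1}\beta .
$$
By (2), the entries of $p$ have degree 0, and those of $q$ and $r$ have degree 1. Also $(z_1,\dots,z_b)^T=X^{-1}(p-r)$. Expanding the determinants gives
$$
\Phi=\pm g\big(\eta-\langle p,p\rangle\big),\qquad H=\pm\Big(\eta-\sum_{j\le b}c_jz_j\Big)=\pm\big(\eta-\langle p,p-r\rangle\big).\tag{5}
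$$
So the part of $gH$ of degree 0 is $\pm\Phi$. Since $\Phi$ is a factor of $gH$, the sign is $+$, and $K$ is effective of degree 1. ∎

**Lemma 5.** *Let $\tau\in\mathcal R$ be simple, and suppose that all factors of $g\tau$ are homogeneous. Then $g\tau$ has length at most two. If there are two factors, their degrees differ by one.*

*Proof.* Suppose that $\gamma$ is a factor of $g\tau$ and that $\Phi\tau$ is a factor of $H\gamma$. Multiplying by $g$ gives the coefficientwise inequality
$$
\Phi\cdot g\tau\le\Phi\gamma+K\gamma .\tag{6}
$$
So $\gamma$ is the entire part of $g\tau$ of degree $\deg\gamma$, and the only other degree that can occur is $\deg\gamma-1$.

*Interior case.* The simple $\Phi\tau$ is a factor of $H\cdot g\tau$, so such a $\gamma$ exists. Thus at most two consecutive degrees occur, and the highest part is simple. Using $H'$ instead shows that the lowest part is simple.

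*Boundary case.* We claim that (6) holds for every irreducible subrepresentation $\gamma$ of $g\rtimes\tau$. Since $\Phi\rtimes\tau$ is irreducible, it suffices to show that the composite
$$
H^\vee\rtimes\gamma\hookrightarrow H^\vee\times g\rtimes\tau\twoheadrightarrow\Phi\rtimes\tau
$$
is nonzero. This is an analogue of a lemma of [KKKO].

Take the functions in $H^\vee\rtimes\gamma$ supported on the open cell $P\bar N$, and restrict them to the general linear group on which $H^\vee\times g$ is defined. Evaluation at the identity maps $\gamma$ onto the irreducible representation $g\otimes\tau$. So the restrictions include all elements of $(H^\vee\times g)\otimes\tau$ supported on the corresponding open cell. Their translates span, so they are not all killed by the map to $\Phi\otimes\tau$. This proves the claim.

By (6), $\gamma$ has multiplicity one. By (H), it is a direct summand of the Hermitian representation $g\rtimes\tau$. If the complement is nonzero, apply (6) to an irreducible subrepresentation of it. That subrepresentation is the entire part of the other degree. ∎

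**Lemma 6.** *A homogeneous element of $\mathcal R$ is a linear combination of homogeneous simples.*

*Proof.* *Interior case.* By (2), the elements with all degrees at most $d$ are spanned by products of a simple of $A$ with a monomial in $c$ of degree at most $d$ in $c_{b+1},\dots,c_n$. These products are effective, so this subspace is spanned by simples. Using $z$, the same holds for the elements with all degrees at least $d$. Intersect the two subspaces.

*Boundary case.* Put $\eta'=\eta-c^TY^{-1}c=\pm f_{n+1}$ and $\mathcal S=A[p,q,\eta,\eta']$. This ring is spanned by homogeneous effective elements. It contains $\Phi$, $K$ and
$$
\langle p+r,p-r\rangle=\eta-\eta'-q^TCq .
$$
For vectors $\alpha_i$ over $\mathcal S$ it contains $g\langle\alpha_1,\alpha_2\rangle$. By Jacobi's formula for the minors of $X^{-1}$, it also contains
$$
g\big(\langle\alpha_1,\alpha_2\rangle\langle\alpha_3,\alpha_4\rangle-\langle\alpha_1,\alpha_4\rangle\langle\alpha_3,\alpha_2\rangle\big).
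$$
Let $\varepsilon_i$ be the $i$-th basis vector, $i\le b$. By (5), modulo the additive group $\mathcal S$,
$$
(\Phi-K)z_i=\pm g\big(\eta-\langle p+r,p\rangle\big)\langle\varepsilon_i,p-r\rangle\equiv\mp g\langle\varepsilon_i,p\rangle\langle p+r,p-r\rangle\equiv0 .
$$

Let $\xi\in\mathcal R=\mathcal S[z_1,\dots,z_b]$ be homogeneous. Then $(\Phi-K)^k\xi\in\mathcal S$ for some $k$. Changing the sign of the part of degree 1 gives $(\Phi+K)^k\xi\in\mathcal S$. Hence $(2\Phi)^{2k}\xi\in\mathcal S$, so this element is a combination of homogeneous simples. Multiplication by $\Phi$ sends distinct simples to distinct simples, so the same is true of $\xi$. ∎

We prove each direction of Theorem B by induction on $n$, and then on the number of $g_b$ at which there is a pole. If there is no such pole, remove a top monomial by Lemma 3. For a flip graph, the same top monomial occurs throughout, because no edge changes it. So assume there is a pole at $g$.

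**A thin simple $\tau$ is a flip graph.** The factors of $g\tau$ are thin and have fewer poles. By induction they are flip graphs without $g$-edges, and hence are homogeneous.

The terms of $\tau$ with a pole at $g$ form a sum of $g$-pairs. This follows from Lemma 2(c), or from Lemma 1(d) after clearing the other denominators. By Lemma 5, $g\tau$ therefore has exactly two factors, and their degrees are distinct. So the expansion of $\tau$ is multiplicity free and satisfies conditions 1 and 2. A $g$-edge joins the two factors, which gives condition 3.

Only two degrees occur, which is condition 4 at $g$. This applies at every pole of level $n-1$. A path with labels of lower level stays in one factor, where condition 4 holds by induction.

**A flip graph $\Gamma$ is simple.** Put $\xi=\sum_{m\in\Gamma}m$. By Lemmas 1(c) and 2(c) and the primality of the variables, $\xi$ lies in $R$ or $\bar R$. So we may work in some $\mathcal R$ containing it.

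Delete the $g$-edges. By induction, $g\xi=\sum_j\gamma_j$ is a sum of homogeneous simples, one for each connected piece. Exactly two degrees $d$ and $d-1$ occur; in the interior case this is condition 4.

For each $\gamma_j$ of degree $d$, choose a factor $\tau_j$ of $H\gamma_j$ such that $\Phi\gamma_j$ is a factor of $g\tau_j$. Lemmas 4 and 5 give
$$
g\tau_j=\Phi\gamma_j+\gamma_j^*,
$$
where $\gamma_j^*$ is zero or is a simple of degree $\deg\Phi+d-1$.

The element $\Phi\xi-\sum_j\tau_j$ is homogeneous. By Lemma 6 it equals $\sum a_\delta\delta$, with each $\delta$ homogeneous and simple. Thus
$$
\sum_{\deg\gamma_k=d-1}\Phi\gamma_k-\sum_{\deg\gamma_j=d}\gamma_j^*=\sum_\delta a_\delta\,g\delta .\tag{7}
$$
Each $g\delta$ is simple by Lemma 5. All its monomials involve $g$, since $\delta$ has no pole there.

Choose $j$ so that its piece meets a $g$-edge. Then $\tau_j$ has a simple pole at $g$, so $\gamma_j^*$ has a monomial not involving $g$. By (7), $\gamma_j^*=\Phi\gamma_k$ for some $k$.

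The polar terms of $\tau_j$ form $g$-pairs. Therefore every $g$-edge that meets piece $j$ or piece $k$ joins these two pieces. By connectedness they make up all of $\Gamma$. So $\Phi\xi=\tau_j$ is simple, and hence so is $\xi$. This proves Theorem B. ∎

**Langlands data.** Attach to $\prod x_v^{e_v}$ the virtual multisegment $\sum e_v\mathfrak m(x_v)$, where $\mathfrak m$ denotes the Langlands multisegment. In the boundary case, take segments up to duality. Give a segment the norm $\text{length}\cdot\text{centre}^2$, and extend additively.

A simple is its standard module plus a combination of standard modules of smaller norm, and products of standard modules are standard. After clearing denominators, this shows that $\Gamma$ has a unique monomial of largest norm. Its multisegment is the Langlands multisegment of $\sum_{m\in\Gamma}m$.

## 5. Proof of Theorem A

For $0<t<\frac12$, the representation $C_{v,t}=x_v\times x_v^\vee$ is unitary, and inducing by it multiplies $\pi_{\rho,t}$ by $x_v^2$. For bad $v$, the representation $C_{v,1/2}=u_v$ is unitary, and inducing by it multiplies $\pi_{\rho,1/2}$ by $x_v$. So unitary induction can clear all denominators without changing any parity used in (U3).

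**Lemma 7.** *Suppose that $\pi_0$ is of Arthur type and that no component of $\pi$ has a pole. Then $\pi$ is unitary if and only if (U3) holds at $t=0$.*

*Proof.* All components are monomials. Remove the bad variables at $t=\frac12$ by (I). Move the good variables at $t=\frac12$ slightly into the interior by (D). These steps preserve irreducibility, by Lemmas 1(b) and 2(b). Now apply (AM2). ∎

**Lemma 8.** *Suppose that exactly one component $\pi_{\rho,t}$ has a pole, and only at $v$. Suppose that $\pi_0$ is of Arthur type and absorbs all good vertices occurring in the expansions. Let $n_s$ be the exponent of $x_v$ in the monomial $\pi_{\rho,s}$, $s\neq t$, and put*
$$
N=\sum_{s>t}n_s\quad(v\text{ good}),\qquad N=e_v(\pi_0)+\sum_{0<s<t}n_s\quad(v\text{ bad}).
$$
*Then $\pi$ is unitary if and only if the pole is simple and $N$ is even.*

*Proof.* Write $u=u_v$. All neighbours of $v$ occur in $\pi_{\rho,t}$, by Lemmas 1(d) and 2(c).

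**Interior case.** We have $\pi_{\rho,t}=(x_v')^km$. Up to duality $x_v'=u\nu^{y_0}$, where $y_0=1-t$ for good $v$ and $y_0=\frac12+t$ for bad $v$. If $k\ge2$, then $\pi$ is irreducibly induced as $(u\nu^{y_0}\times u\nu^{-y_0})\rtimes\pi'$. It is not unitary, by (I) and (G). So let $k=1$.

Suppose first that $v$ is bad and $e_v(\pi_0)=1$. By (1) and absorption,
$$
u\nu^{1/2}\times u\nu^{1/2}\rtimes\pi_0=M_v^+\rtimes\pi_0+M_v^-\rtimes\pi_0
$$
has length two. Here $M_v^\pm$ are taken at $t=0$ and are unitary. Hence $u\nu^{1/2}\rtimes\pi_0$ has length two, and one of its factors $\pi_1$ satisfies $u\nu^{1/2}\rtimes\pi_1=M_v^+\rtimes\pi_0$. Replace $\pi$ by the irreducible representation $M_v^+\rtimes\pi$. This does not affect unitarity, by (I).

Now, in all cases, extract $x_v'$ and all copies of $x_v$ from the interior components. If $v$ is good, also extract $x_v$ from the boundary component when it occurs there. In the case just considered, also extract $u\nu^{1/2}$ from the good parity part. We obtain
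$$
\pi=u\nu^{y_0}\times u\nu^{y_1}\times\dots\times u\nu^{y_l}\rtimes\pi^\flat,\qquad 0<y_i\le\tfrac12<y_0<1\quad(i\ge1).
$$
Exactly $N$ of $y_1,\dots,y_l$ exceed $1-y_0$.

This induced representation is irreducible for all $y\in(0,1)^{l+1}$ with $y_i+y_j\ne1$ for $i\ne j$. Indeed, no interior component acquires both $x_v$ and $x_v'$, and at most one $y_i$ equals $\frac12$. So Lemmas 1 and 2, and the choice of $\pi^\flat$, apply.

Any two of these $N$ exponents can be moved to a common value in $(1-y_0,\frac12)$ and then removed, by (D), (G) and (I).

If $N$ is odd, one of them remains. Move it up to $y_0$. As in the case $k\ge2$, the result is not unitary.

If $N$ is even, none remains, and we can lower $y_0$. Lower it to $\frac12$ if we extracted a factor from the good parity part, and slightly below $\frac12$ otherwise. The result has no poles, and its good parity part is $M_v^+\rtimes\pi_0$ or $\pi_0$. It is unitary by absorption and Lemma 7.

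**Boundary case, simple pole.** Let $\pi[\gamma]$ denote $\pi$ with the component $\tau=\pi_{\rho,1/2}$ replaced by $\gamma$. The element $x_v'$ is a single $v$-pair, so it is simple. Moving it slightly into the interior shows that $\pi[x_v']$ is unitary if and only if $N$ is even.

We need the following observation. If $\pi[\gamma]$ is unitary and $w$ is bad or absorbed, then $\pi[\gamma']$ is unitary for every factor $\gamma'$ of $x_w\gamma$. For bad $w$ this is (I). For good $w$, apply (D) to $u_w\nu^s\rtimes\pi[\gamma]$, which is irreducible for $0\le s<\frac12$ and unitary at $s=0$.

By Theorem B, $\tau=m(1+\iota_v)/x_v$. With $\kappa$ as in (4), the elements $\kappa\tau$ and $mM_v^-x_v'$ have the same residue. Their difference is thus a combination of simples without poles. Hence the simple $\kappa\tau$ is a factor of $mM_v^-x_v'$.

Likewise $mM_v^-\tau$ and $m^2x_v'$ have the same residue. Modulo $x_v$, the square $m^2$ is a nonzero polynomial with positive coefficients in the other bad variables. If $\mu$ is one of its monomials, the simple $\mu x_v'$ is a factor of $mM_v^-\tau$.

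By the observation and (I), $\pi[\tau]$ is unitary if and only if $\pi[x_v']$ is.

**Boundary case, multiple pole.** Suppose that $\pi$ is unitary. After inducing by a power of $u$ and passing to a factor, we may assume that the pole is double. Choose a factor $\gamma$ of $x_v\tau$ with a simple pole. Then $\pi[\gamma]$ is unitary.

For small $y>0$, the representation $u\nu^y\times u\nu^{-y}\rtimes\pi$ is unitary. Move the second exponent to $0$. By (D), $u\nu^y\rtimes\pi[\gamma]$ is unitary as well. The values of $N$ for these last two representations with a simple pole differ by one. This contradicts the previous case. ∎

**Invariance of $e_v$.** Let $v$ be bad, and let $\pi'$ be of Arthur type and absorb the neighbours of $v$. For $e\in\{0,1\}$, Lemma 8 shows that
$$u_v\nu^{3/4}\times(u_v\nu^{1/3})^{e}\rtimes\pi'$$
is unitary exactly when $e=e_v(\pi')$. By (I), this unitarity persists when $\pi'$ is replaced by a factor of its induction by good Speh representations. So $e_v$ is unchanged on passing to such a factor.

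From now on let $U_0$ be the product of the $u_w$ over all good $w$ occurring in the expansions of the components of $\pi$. If $\pi_0$ is of Arthur type, then for every active bad $v$,
$$
E_v(0)=\{e_v(\pi_0'):\pi_0'\text{ a factor of }U_0\rtimes\pi_0\}.\tag{8}
$$

**Necessity.** Let $\pi$ be unitary. Condition (U1) is (AM1).

By unitary induction and passage to a factor, we can replace any component by any one of its monomials, multiplied by a square. These choices can be made independently for different components. Doing this for all components, Lemma 7 gives (U3) at $t=0$.

Let $v$ be active at $t>0$. Replace all the other components by monomials in this way. In $\pi_{\rho,t}$, clear all denominators except $x_v$, and choose a factor whose pole has the original order. Replace $\pi_0$ by any factor of $U_0\rtimes\pi_0$. Every representation so obtained is unitary. Lemma 8 and (8) show that the pole is simple and that (U3) holds at $(v,t)$.

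**Sufficiency.** Assume (U1)–(U3). Let $\Gamma_{\rho,t}$ be the flip graphs of the components. Let $U$ be the product of $U_0$ and the $C_{v,t}$, over all pairs with $v$ active at $t>0$. It is irreducible and unitary.

By (J), (M) and Theorem B, $U\rtimes\pi$ is multiplicity free. Its factors are indexed by a factor $\pi_0'$ of $U_0\rtimes\pi_0$ together with one monomial in each $\Gamma_{\rho,t}$. Each of them is unitary, by absorption and Lemma 7.

Fix a nondegenerate invariant Hermitian form on $\pi$, and induce it. By (H), $U\rtimes\pi$ is the orthogonal sum of its factors. The form is definite on each, with some sign. We show that all the signs agree.

Suppose $U=U_1\times U_2$ is a splitting of the product defining $U$. Then $U_2\rtimes\pi$ is also multiplicity free, so it is the orthogonal sum of its factors. If one of them, $\pi'$, is unitary, then all factors of $U_1\rtimes\pi'$ have the same sign. We apply this twice.

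1. Take $U_1=U_0$. Each factor of $U_2\rtimes\pi$ has good parity part $\pi_0$ and no poles. It is unitary by Lemma 7 and (U3). So the sign does not depend on $\pi_0'$.
2. Take $U_1=C_{v,t}$. Choose $\pi_0'$, a $v$-edge of $\Gamma_{\rho,t}$, and a monomial in each other graph. These choices determine a factor of $U_2\rtimes\pi$ with a single simple pole. It is unitary by Lemma 8, (8) and (U3). So the sign is the same at both ends of the edge.

The graphs are connected, so the induced form is definite. Evaluating it on functions of small support shows that the form on $\pi$ is definite. This proves Theorem A. ∎

## 6. Proof of Corollary C

By §1.2 and [T1], we may assume that all representations involved are weakly real.

1. Aubert duality respects (J), preserves Arthur type, and sends $u_{(\rho,a,b)}\nu^s$ to $u_{(\rho,b,a)}\nu^s$. It therefore transposes all expansions, active vertices and sets $E_v$. Conditions (U1)–(U3) are invariant under transposition.

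2. Condition (U1) splits over $\rho$ by (M). By (J), conditions (U2) and (U3) for a given $\rho$ depend only on $X_\rho(\pi)$.

3. By [T1], $U$ is a product of good $u_v$ and of representations $C_{v,t}$. The former act on $\pi_0$ without multiplicities, by (M). The latter multiply each component by a monomial, which at the boundary involves only bad variables. By Theorems A and B, the resulting expansions have all coefficients equal to 1, so no factor is repeated. ∎
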